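\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bs}{\mathbf s}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cl}{Cl}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
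\newtheorem{cor}[equation]{Corollary}
\newtheorem{mydef}[equation]{Definition}

\title[Power savings for nilpotent torsors]{Power savings for torsors of bounded height under nilpotent group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Malle conjecture, $G$-torsor, multiple Dirichlet series, large sieve}

\begin{document}

\begin{abstract}
Darda and Yasuda conjectured an asymptotic for the number of torsors of bounded height under a finite \'etale tame group scheme $G$ over a global field, and proved it for commutative $G$. We prove it, with lower order terms, local conditions and a power-saving error term, when $G$ is nilpotent and each ramification type of minimal weight generates a commutative subgroup. This covers every height on every constant tame group of nilpotency class two, over every global field. Over number fields, Alberts and Bucur had obtained such an expansion under a Lindel\"of-type hypothesis, with an undetermined power of the logarithm. Over $\QQ$ we go further, and prove the Malle conjecture with a power saving for all $2$-groups of class three.
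\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counting torsors}
The Malle conjecture \cite{Ma} predicts how many extensions of a number field with a given Galois group have bounded discriminant. Darda and Yasuda \cite{DY} extended the prediction to group schemes and to general heights. We recall their setting.

Let $G$ be a finite \'etale group scheme over a global field $F$, of order $n>1$ prime to the characteristic. We also write $G$ for its group of geometric points, and $BG(F)$ for the set of isomorphism classes of $G$-torsors. A \emph{sector} is a non-trivial orbit of $G\rtimes\Gamma_F$ on $G(-1)=\Hom(\mu_n,G)$, where $G$ acts by conjugation. Outside a fixed finite set of places, a ramified local torsor has a \emph{type}, which is a sector (see Subsection~\ref{ss:ext}).

Give each sector $C$ a weight $c(C)>0$. A \emph{height} is a product $H(x)=\prod_vH_v(x_v)$ of functions $H_v:BG(F_v)\to\RR_{>0}$ such that, outside finitely many exceptional places, $H_v$ equals $1$ on unramified torsors and $q_v^{c(C)}$ on torsors of type $C$. The sectors of smallest weight are called \emph{minimal}. Let $1/a$ be their weight and $b$ their number. Certain accumulating torsors have to be discarded. The remaining ones are called \emph{secure} (see Subsection~\ref{ss:strata}).

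\begin{conj}[{\cite[Conjecture 1.3.1]{DY}}]\label{conj}
The number of secure $x\in BG(F)$ with $H(x)\le B$ has order of magnitude $B^a(\log B)^{b-1}$. If $F$ is a number field, it is asymptotic to a positive multiple of this function.
\end{conj}

The main theorem of \cite{DY} proves the conjecture, together with an equidistribution statement, for commutative $G$. See also \cite{AO}. For commutative $G$ over a number field, Alberts \cite{Al} obtained a power-saving error term.

\subsection{Non-commutative $G$}

\subsubsection{} The asymptotics known for nilpotent groups include the following.
\begin{itemize}
\item Groups over number fields whose minimal elements are central \cite{KP}, or all lie in a single abelian normal subgroup \cite{ALWW}.
\item Over $\QQ$, the group $D_4$ ordered by conductor \cite{ASVW} or by octic discriminant \cite{SV}, and the Heisenberg group in degree $9$ \cite{FKo}.
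\item Arbitrary tame groups over $\mathbb F_q(t)$, provided that $q$ is large in terms of the group \cite{LL,Sa}.
\end{itemize}

\subsubsection{} The closest work to ours is that of Alberts and Bucur \cite{AB}. They consider, over number fields, nilpotent groups whose minimal elements lie in a \emph{union} of abelian normal subgroups, and twisted versions of these. Assuming a Lindel\"of bound in the conductor aspect for a family of Hecke $L$-functions, in a half-plane $\Re(s)>\gamma$ with $\gamma<1$, they obtain an asymptotic with a power saving \cite[\S\S1.6--1.7]{AB}. The result is unconditional when known subconvexity bounds suffice, as for $D_4$, for $Q_8\rtimes C_2$ and for a list of further groups of degrees $8$ and $16$ \cite[\S1.4]{AB}. Their method does not determine the exponent of $\log B$.

\subsection{Principal results}

\subsubsection{} We call a sector \emph{commutative} if the images of its elements generate a commutative subgroup of $G$. Different sectors are not required to commute with each other. Let $E$ be the splitting field of $G$ and $\mu_n$. We call a torsor \emph{full} if it stays connected over $E$.

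For a finite set of places $\Sigma$ and $U\subset\prod_{v\in\Sigma}BG(F_v)$, let $N(U,B)$ be the number of secure $x\in BG(F)$ with $(x_v)_{v\in\Sigma}\in U$ and $H(x)\le B$. Let $|\Sigma|$ be the product of the $q_v$ over the finite places of $\Sigma$.

\begin{thm}\label{thmA}
Let $F$ be any global field. Suppose that $G$ is nilpotent and that every minimal sector is commutative. There exists $\delta>0$ such that, uniformly in $\Sigma$, $U$ and $B\geq 1$,
\begin{equation}\label{eq:main}
N(U,B)=B^a\sum_{i=0}^{b-1}p_i\cdot(\log B)^i+O\big(|\Sigma|^2B^{a-\delta}\big).
\end{equation}
The $p_i$ depend on $U$. They are constants if $F$ is a number field, and bounded periodic functions of $\log B$ if $F$ is a function field. If $U$ contains the image of a full torsor, then $p_{b-1}$ is bounded below by a positive constant. This is the case when no local condition is imposed, so Conjecture~\ref{conj} holds for $G$ and $H$.
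\end{thm}

The hypothesis holds for \emph{every} height if $G$ is commutative. The same is true if $G$ is constant and each element commutes with its conjugates, for instance if $G$ has class $2$ or exponent $3$. The field of constants of a function field may be small.

The theorem also holds with each torsor weighted by $1/\#\Aut(x)$. Over a number field it shows that the proportion of secure torsors lying in any given $U$ has a limit. Hence they equidistribute in $\prod_vBG(F_v)$, for a probability measure whose support contains all full torsors.

\subsubsection{} Over $\QQ$ we can treat some non-commutative sectors. A height is \emph{inertial} if $H_\infty$ is constant and each $H_p$ depends only on the restriction of the torsor to the inertia group. Discriminants and Artin conductors have this property.

\begin{thm}\label{thmB}
Let $F=\QQ$, let $G$ be nilpotent and let $H$ be inertial. Let $D_0$ be the group of central $\QQ$-points of $G$ of order at most $2$. Suppose that every minimal sector generates a commutative subgroup of $G/D_0$. Then \eqref{eq:main} holds for the count without local conditions, and $p_{b-1}>0$.
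\end{thm}

\begin{cor}\label{corMalle}
Let $F$ be a number field and $G\subset\mathfrak S_m$ a non-trivial nilpotent transitive group. Assume one of the following:
\begin{enumerate}
\item each element of minimal index commutes with its conjugates;
\item $F=\QQ$, the Sylow $2$-subgroup has class at most $3$, and the other Sylow subgroups have class at most $2$.
\end{enumerate}
Then the number of degree $m$ extensions of $F$ with group $G$ and discriminant of norm at most $B$ is $B^aP(\log B)+O(B^{a-\delta})$ for some $\delta>0$. Here $P$ is a polynomial of degree exactly $b-1$, and $a,b$ are Malle's exponents.
\end{cor}

For example, Galois extensions of $\QQ$ whose group is the Heisenberg group over $\mathbb F_4$ have the order of growth $B^{1/32}(\log B)^8$ conjectured in \cite{MS}. The method also applies to class groups, whose $4$-rank and higher $2$-power ranks were studied by Fouvry--Kl\"uners \cite{FKl} and Smith \cite{Sm} without power savings.

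\begin{cor}\label{corCl}
Let $k\ge1$. There exist $\delta>0$ and a polynomial $P$ of degree $2^k-1$ such that, with $K$ ranging over imaginary quadratic fields,
\[\sum_{|\Delta_K|\le B}\big(\#\Cl(K)[8]\big)^k=BP(\log B)+O(B^{1-\delta}).\]
\end{cor}

\subsubsection{} One would like to have \eqref{eq:main} for all nilpotent $G$, and we do not prove this. We expect it to require power savings for symbols generalizing the spin of prime ideals \cite{FIMR}. Also, our $\delta$ is small, and we do not identify $p_{b-1}$ with the constant predicted by Loughran and Santens \cite{LS}.

\subsection{Overview}

\subsubsection{} Section~\ref{s:lifts} sorts torsors by their monodromy group. Section~\ref{s:L} shows that the $L$-functions we meet satisfy the Lindel\"of bound on average, in a fixed half-plane $\Re(s)>1-\delta$. We apply a large sieve to high powers of Dirichlet polynomials. This device goes back to Linnik. See \cite{DK} for automorphic families and \cite{LTZ,LOS} for Artin characters. Nilpotency is used to split our representations into pieces which are induced from characters and which are orthogonal as soon as their ramification differs.

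\subsubsection{} Section~\ref{s:comm} proves Theorem~\ref{thmA}. A single sector is handled by the Poisson formula, as in \cite{FLN,AO,DY}. The idea of giving each sector its own variable and applying Bochner's tube theorem is that of Alberts and Bucur \cite{AB}. We then determine the order of the pole, by a positivity argument in several variables in the spirit of Landau's lemma. Section~\ref{s:Q} proves Theorem~\ref{thmB}, by splitting a sector into commutative ones weighted by Brauer invariants, and deduces the corollaries.

\subsection{Conventions}
From now on $G$ is nilpotent. We write $\Gamma_F\supset\Gamma_v\supset I_v$ for the absolute Galois group, a decomposition group and its inertia group. The residue field at $v$ has $q_v$ elements, and the field of constants of a function field has $q$ elements.

Fix a finite set $S$ of places containing the infinite places, the exceptional places of $H$, the places dividing $n$ or ramified in $E$, and those with $q_v\le4n^4$. Gothic letters $\fm,\fn,\dots$ denote finite sets of places outside $S$, and $|\fm|=\prod_{v\in\fm}q_v$. There are $O(R)$ such sets with $|\fm|\le R$, and $k^{\#\fm}\ll_k|\fm|^\epsilon$. An estimate involving $\epsilon$ is asserted for all $\epsilon>0$. Implied constants may depend on $F,G,H,S,\epsilon$.

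A function $M(\fm)\ge0$ is \emph{moderate} if $\sum_\fm M(\fm)|\fm|^{-1-\epsilon}<\infty$ for all $\epsilon>0$. Its product with any non-negative function $\ll|\fm|^\epsilon$ is then moderate. So are
\[\sum_{\fd\subset\fm}M(\fd)\qquad\text{and}\qquad\sum_{\fn\cap\fm=\emptyset}M(\fm\cup\fn)|\fn|^{-\sigma}\quad(\sigma>1\text{ fixed}).\]

Finally, put $\ell(s)=s-1$ for number fields. For function fields put $\ell(s)=1-q^{d(1-s)}$, where $d=(n[E:F])!$.

\section{Torsors and lifts}\label{s:lifts}

\subsection{Extensions}\label{ss:ext}
By an \emph{extension} we mean an exact sequence
\[1\to J\to\Pi\to\Gal(E/F)\to1\]
with $J$ nilpotent of order dividing $n$. There are finitely many up to isomorphism. A \emph{lift} is a continuous homomorphism $\Gamma_F\to\Pi$ compatible with the maps to $\Gal(E/F)$. Let $X(\Pi)$ be the set of lifts and $X^\circ(\Pi)$ the subset of surjective ones. Let $X_v(\Pi)$ be the finite set of local lifts $\Gamma_v\to\Pi$ modulo conjugation by $J$.

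The group $\Pi$ acts on $J(-1)=\Hom(\mu_n,J)$ by ${}^fg(\zeta)=f\,g(f^{-1}\zeta)f^{-1}$. The non-trivial orbits are the \emph{sectors} of $\Pi$.

Let $v\notin S$. A local lift $x$ is tame, and $x|_{I_v}$ factors through the canonical map $I_v\to\mu_n$. This defines $g_v(x)\in J(-1)$. To give $x$ is to give $g_v(x)$ together with an element $x(\Frob_v)\in\Pi$ which fixes it and lies above the Frobenius of $E/F$. In particular $\#X_v(\Pi)\le n^2$. We say that $x$ has \emph{type} $C$ at $v$ if $g_v(x)\in C$. For a global lift, or a representation of $\Gamma_F$, we denote by $\fr(\cdot)$ the set of ramified places outside $S$.

The following bound is standard; compare \cite{KM}.

\begin{lem}\label{lem:count}
The number of $x\in X(\Pi)$ with $\fr(x)\subset\fm$ is $\ll|\fm|^\epsilon$.
\end{lem}

\begin{proof}
We use induction on $\#J$. If $J\neq1$, its centre $Z$ is a non-trivial $\Gal(E/F)$-module. Two such lifts with the same image in $X(\Pi/Z)$ differ by a cocycle $\Gamma_F\to Z$ unramified outside $S\cup\fm$. Up to $O(1)$ choices, this cocycle is determined by its restriction to $\Gamma_E$, which is a homomorphism. By class field theory there are $O(1)^{1+\#\fm}$ such homomorphisms.
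\end{proof}

\subsection{Secure torsors}\label{ss:strata}
Let $\Pi_0=G\rtimes\Gal(E/F)$. Then $BG(F)=X(\Pi_0)/G$ and $BG(F_v)=X_v(\Pi_0)$. The full torsors come from $X^\circ(\Pi_0)$. We have
\[X(\Pi_0)=\bigsqcup_\Pi X^\circ(\Pi),\]
where $\Pi$ runs over the subgroups of $\Pi_0$ that map onto $\Gal(E/F)$. Each is an extension with $J=\Pi\cap G$. We call a sector of $\Pi$ minimal if it lies in a minimal sector of $G$, and let $b(\Pi)$ be the number of minimal sectors of $\Pi$.

Let $x\in X^\circ(\Pi)$. The closed subgroups of the inner twist of $G$ by $x$ are the subgroups $R\subset G$ normalized by $\Pi$. The criterion of \cite[Proposition 2.6.4]{DY} therefore reads as follows: \emph{$x$ is secure if and only if, for every such $R$, the group $R\Pi$ has at most $b$ orbits on the elements of $R(-1)$ of weight $1/a$.}

\begin{lem}\label{lem:strata}
\begin{enumerate}
\item Whether $x\in X^\circ(\Pi)$ is secure depends only on $\Pi$, and so does $\#\Aut(x)$.
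\item If $x$ is secure, then $b(\Pi)\le b$.
\item Full torsors exist and are secure.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\Aut(x)$ is the centralizer of $\Pi$ in $G$. With the criterion this gives (1). For (2), take $R=J$. If $\Pi=\Pi_0$, the orbits in the criterion are minimal sectors of $G$, so $x$ is secure. Finally, $X^\circ(\Pi_0)\ne\emptyset$ by Shafarevich's theorem that every finite split embedding problem with nilpotent kernel over a global field has a surjective solution \cite[Chapter IX, \S6]{NSW}.
\end{proof}

\section{$L$-functions on average}\label{s:L}

\subsection{Induced representations}\label{ss:facts}

\subsubsection{} Let $\mathcal R$ be the set of Artin representations $\rho=\Ind_{\Gamma_K}^{\Gamma_F}\chi$ such that $\chi$ is a character, $[K:F]\le n$, and $\rho(\Gamma_E)$ is nilpotent of order dividing $n$. For any Artin representation with $\fr(\rho)\subset\fm$, put
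\[L^\flat_\fm(s,\rho)=\prod_{v\notin S\cup\fm}\big(1+\tr\rho(\Frob_v)\,q_v^{-s}\big).\]
We use three standard facts.

\smallskip
(a) If $\dim\rho\le n^2$, then on $\Re(s)\ge3/4$ the quotient $L^\flat_\fm(s,\rho)/L(s,\rho)$ and its inverse are holomorphic and $\ll|\fm|^\epsilon$. Indeed, by the choice of $S$ all local factors of the quotient are bounded above and below, and outside $S\cup\fm$ they are $1+O(q_v^{-3/2})$.

\smallskip
(b) If $\rho\in\mathcal R$, then $L(s,\rho)$ is a Hecke $L$-function. Its conductor is $\ll|\fm|^n$. (In positive characteristic, all wild ramification comes from $E$.) Its poles in $\Re(s)>0$ come from the trivial character, or from characters of constant field extensions, contained in $\rho$. A character occurs at most once in $\rho$, so these poles are simple, and they are zeros of $\ell$. The convexity bound \cite[Chapter 5]{IK}, or Weil's Riemann hypothesis for function fields, gives
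\[\ell(s)L(s,\rho)\ll(|\fm||s|)^{O(1)}\qquad(\Re(s)\ge3/4).\]
If $\rho$ contains no everywhere unramified character, then $L(s,\rho)$ is entire and itself satisfies this bound. This last statement also holds for $\rho\otimes\overline{\rho'}$ with $\rho,\rho'\in\mathcal R$, since by Mackey's formula it is a sum of representations induced from characters.

\smallskip
(c) If $\rho\in\mathcal R$ and $\chi=1$, then $L(s,\rho)=\zeta_K(s)$ and
\[\Res_{s=1}L^\flat_\fm(s,\rho)\gg|\fm|^{-\epsilon}.\]
This follows from (a) and the Brauer--Siegel theorem in bounded degree \cite{Br}, or from the Riemann hypothesis for function fields.

\subsubsection{} We call $\rho$ \emph{pure} if $\fr(\theta)=\fr(\rho)$ for every irreducible constituent $\theta$ of $\rho$.

\begin{lem}\label{lem:pure}
Every $\rho\in\mathcal R$ is a direct sum of pure elements of $\mathcal R$.
\end{lem}

\begin{proof}
We use induction on the dimension. Let $Q=\rho(\Gamma_F)$ and $P=\rho(\Gamma_E)$. The centre $Z$ of $P$ is normal in $Q$. Write $\rho=\Ind_{Q'}^Q\chi$. The restriction of $\Ind_{Q'}^{Q'Z}\chi$ to $Z$ is $\Ind_{Q'\cap Z}^Z\chi$, which is multiplicity free. Its eigenspaces are therefore lines, permuted by $Q'Z$. Each orbit of lines gives a summand of $\rho$ induced from a character of a subgroup containing $Z$. If there are several orbits, we conclude by induction.

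If there is one orbit, the characters of $Z$ occurring in $\rho$ are conjugate under $Q$. An irreducible constituent $\theta$ thus contains all of them, and so is faithful on $Z$. A non-trivial normal subgroup of the nilpotent group $P$ meets $Z$, hence $\theta$ is faithful on $P$. Since $\rho(I_v)\subset P$ for $v\notin S$, we get $\fr(\theta)=\fr(\rho)$.
\end{proof}

\subsection{The average bound}

\begin{prop}\label{prop:lind}
There exist $\delta,A>0$ and a moderate function $M$ such that
\[|\ell(s)L^\flat_\fm(s,\rho)|\le M(\fm)|s|^A\]
for $\Re(s)>1-\delta$, all $\fm$, and all $\rho\in\mathcal R$ with $\fr(\rho)\subset\fm$.
\end{prop}

\begin{proof}
Let $R\ge2$. Let $\mathcal F$ be a set of pure elements of $\mathcal R$ whose sets $\fr(\rho)$ are non-empty, pairwise distinct and of norm at most $R$. Then $\#\mathcal F\ll R$. Write $L^\flat_{\fr(\rho)}(s,\rho)=\sum_\fn\lambda_\rho(\fn)|\fn|^{-s}$, so that $\lambda_\rho(\fn)\ll|\fn|^\epsilon$. All estimates below are uniform in $\mathcal F$.

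\smallskip
(1) \emph{The large sieve.} For $\rho\ne\rho'$ in $\mathcal F$ we have
\[\sum_\fn\lambda_\rho(\fn)\overline{\lambda_{\rho'}(\fn)}|\fn|^{-s}=L^\flat_{\fr(\rho)\cup\fr(\rho')}(s,\rho\otimes\overline{\rho'}).\]
By purity, neither $\rho$ nor $\rho\otimes\overline{\rho'}$ contains an everywhere unramified character. By (a) and (b), there is $A\ge1$ such that this series and $L^\flat_{\fr(\rho)}(s,\rho)$ are holomorphic and $\ll(R|s|)^A$ on $\Re(s)\ge3/4$. Mellin inversion gives
\[\sum_\fn\lambda_\rho(\fn)\overline{\lambda_{\rho'}(\fn)}e^{-|\fn|/Y}\ll R^AY^{3/4}.\]
For $\rho=\rho'$ the sum is $\ll Y^{1+\epsilon}$. So the Gram matrix formed by these sums has norm $\ll Y^{1+\epsilon}+R^{A+1}Y^{3/4}$. By duality, for $Y\ge R^{8A}$ and any complex numbers $\alpha_\fn$,
\begin{equation}\label{eq:sieve}
\sum_{\rho\in\mathcal F}\Big|\sum_{|\fn|\le Y}\alpha_\fn\lambda_\rho(\fn)\Big|^2\ll Y^{1+\epsilon}\sum_{|\fn|\le Y}|\alpha_\fn|^2.
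\end{equation}

\smallskip
(2) \emph{High moments.} Let $W_\rho=\sum_{|\fn|\le N}\alpha_\fn\lambda_\rho(\fn)$ with $|\alpha_\fn|\le1$. We claim that
\begin{equation}\label{eq:moment}
\sum_{\rho\in\mathcal F}|W_\rho|^{2k}\ll_kN^{2k+\epsilon}\qquad\text{if }N^k\ge R^{8A}.
\end{equation}
Expand $W_\rho^k$ as a sum over $(\fn_1,\dots,\fn_k)$. Let $\fd_i$ be the set of places of $\fn_i$ which also lie in another $\fn_j$, and put $\Delta=\prod_i|\fd_i|$. The sets $\fn_i\setminus\fd_i$ are disjoint. Hence the terms with a given tuple $(\fd_i)$ add up to
\[\prod_i\lambda_\rho(\fd_i)\sum_{|\fn|\le N^k/\Delta}\alpha'_\fn\lambda_\rho(\fn),\]
where $|\alpha'_\fn|\le k^{\#\fn}$ and $\alpha'_\fn$ does not depend on $\rho$. By \eqref{eq:sieve} with $Y=N^k$, this has norm $\ll_kN^{k+\epsilon}\Delta^{-1/2}$ in $\ell^2(\mathcal F)$. A place occurring in some $\fd_i$ occurs in at least two of them, so the sum of $\Delta^{-1/2}$ over all tuples with $\Delta\le N^k$ is $\ll_kN^\epsilon$. The triangle inequality gives \eqref{eq:moment}.

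\smallskip
(3) \emph{A fixed saving.} Put $\|W\|=(R^{-1}\sum_{\rho\in\mathcal F}|W_\rho|^n)^{1/n}$ and $\delta_1=1/(64nA)$. Then
\begin{equation}\label{eq:saving}
\|W\|\ll R^\epsilon N^{1-\delta_1}\qquad(1\le N\le R^{16A}).
\end{equation}
For $N\le R^\epsilon$ the trivial bound suffices. Otherwise take $k=\lceil16nA\log R/\log N\rceil$. Then $n\le k\le32nA\log R/\log N$, so $k$ is bounded in terms of $\epsilon$ and $R^{-1/(2k)}\le N^{-\delta_1}$. H\"older's inequality and \eqref{eq:moment} give $\|W\|\ll R^{-1/(2k)}N^{1+\epsilon}$, which proves \eqref{eq:saving}.

\smallskip
(4) \emph{Pure representations.} Let $\Re(s)\ge1-\delta_1$ and $Y=R^{8A}$. Moving the contour in $\int L^\flat_{\fr(\rho)}(s+w,\rho)\Gamma(w)Y^wdw$ to $\Re(w)=-1/8$ yields
\[L^\flat_{\fr(\rho)}(s,\rho)=\sum_{|\fn|\le Y^2}\lambda_\rho(\fn)|\fn|^{-s}e^{-|\fn|/Y}+O(|s|^A).\]
Split the sum dyadically and apply \eqref{eq:saving} and (a). We obtain $\|L(s,\cdot)\|\ll R^\epsilon|s|^A$. Since $\mathcal F$ was arbitrary,
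\[\sum_{1<|\fd|\le R}\ \sup_\rho|L(s,\rho)|^n\ll R^{1+\epsilon}|s|^{nA},\]
where the supremum is over the pure $\rho\in\mathcal R$ with $\fr(\rho)=\fd$. Consequently the function
\[M_0(\fd)=\iint_{\Re(s)>1-\delta_1}\sup_\rho\big|s^{-A-3}L(s,\rho)\big|^n\,d\Re(s)\,d\Im(s)\qquad(\fd\neq\emptyset)\]
is moderate. The mean value inequality on discs of radius $\delta_1/2$ shows that $|L(s,\rho)|^n\ll M_0(\fd)|s|^{n(A+3)}$ for these $\rho$ and $\Re(s)>1-\delta_1/2$.

\smallskip
(5) \emph{The general case.} By Lemma~\ref{lem:pure}, write $\rho=\rho_0\oplus\rho_1\oplus\dots\oplus\rho_j$ with $j\le n$. Here $\rho_0$ collects the pure summands unramified outside $S$, and $\rho_1,\dots,\rho_j$ are the others. There are finitely many possibilities for $\rho_0$. As a character occurs at most once in $\rho_0$, the function $\ell(s)L(s,\rho_0)$ is holomorphic and of polynomial growth on $\Re(s)\geq3/4$. Moreover
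\[\prod_{i=1}^j|L(s,\rho_i)|\le1+\sum_{i=1}^j|L(s,\rho_i)|^n\ll|s|^{n(A+3)}\Big(1+\sum_{\emptyset\ne\fd\subset\fm}M_0(\fd)\Big).\]
The last factor is moderate. We conclude by (a), after increasing $A$.
\end{proof}

\section{Proof for commutative sectors}\label{s:comm}

\subsection{One sector}
Fix an extension $\Pi$. A \emph{test function of level $\fm$} is a function $\phi:\prod_{v\in S\cup\fm}X_v(\Pi)\to[-1,1]$. For a sector $C$, put
\[Z^C_\phi(s)=\sum_x\phi(x)\,|\fr(x)\setminus\fm|^{-s},\]
where $x$ runs over the elements of $X^\circ(\Pi)$ that have type $C$ at every place of $\fr(x)\setminus\fm$. By Lemma~\ref{lem:count}, the series converges absolutely for $\Re(s)>1$.

\begin{mydef}
The sector $C$ is \emph{good} if there are $\delta,A>0$ and a moderate function $M$ such that the following hold, uniformly for all $\fm$ and all test functions $\phi$ of level $\fm$.
\begin{enumerate}
\item[(G1)] The function $\ell(s)Z^C_\phi(s)$ extends holomorphically to $\Re(s)>1-\delta$ and is bounded there by $M(\fm)|s|^A$.
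\item[(G2)] If $\phi\ge0$, and $\phi(x_0)=1$ for some $x_0\in X^\circ(\Pi)$ with $\fr(x_0)\subset\fm$, then $\Res_{s=1}Z^C_\phi\gg|\fm|^{-\epsilon}$.
\end{enumerate}
\end{mydef}

\subsubsection{} We recall the Poisson formula (see \cite{AO} and \cite[\S3.4]{DY}). Let $T$ be a finite $\Gamma_F$-module killed by $n$, and $T^*=\Hom(T,\mu_n)$. Give each point of $H^1(F_v,T)$ the mass $1/\#H^0(F_v,T)$. Let $f$ be an integrable function on the restricted product of these groups, invariant under a compact open subgroup. Then
\begin{equation}\label{eq:poisson}
\sum_{t\in Z^1(\Gamma_F,T)}f(t)=\frac{\#T}{\#H^0(F,T^*)}\sum_{\eta\in H^1(F,T^*)}\int f(t)\langle\eta,t\rangle\,dt,
\end{equation}
where $\langle\,,\rangle$ is the product of the local Tate pairings. For the indicator function of a coset of a compact open subgroup, this is Poitou--Tate duality together with the Greenberg--Wiles formula \cite[Chapter VIII, \S\S6--7]{NSW}. The general case follows by summing over cosets, as only finitely many $\eta$ contribute.

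Suppose that $v\notin S$ and that $T$ is unramified at $v$. The residue map $H^1(F_v,T)\to T(-1)^{\Frob_v}$ is onto, and its kernel is the group of unramified classes, which has mass $1$. If $\eta$ is unramified at $v$, its pairing with a class of residue $g$ is
\[\eta_v(g):=\exp\big(2\pi i\,(\eta(\Frob_v)\circ g)/n\big),\]
where $\Hom(\mu_n,\mu_n)=\ZZ/n\ZZ$ and the sign of the pairing is normalized suitably \cite[\S2.4 and Lemma 3.2.1]{DY}.

\begin{prop}\label{prop:one}
Every commutative sector is good.
\end{prop}

\begin{proof}
Let $T\subset J$ be the subgroup generated by the images of the elements of $C$. It is commutative, normal in $\Pi$, and acts trivially on $C$. We sort the lifts counted by $Z^C_\phi$ according to their image $y\in X^\circ(\Pi/T)$. Since $\fr(y)\subset\fm$, there are $\ll|\fm|^\epsilon$ such $y$.

Let $x\in X(\Pi)$ lie above such a $y$. Then $x(\Gamma_F)$ is transitive on $C$. If $x$ has type $C$ at some place, $x(\Gamma_F)$ contains the image of one element of $C$, hence of all of them, and so $x$ is surjective. Dropping the condition that $x$ be surjective therefore changes $Z^C_\phi$ by a constant $\ll|\fm|^\epsilon$.

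Fix a lift $x_y$ of $y$, discarding $y$ if there is none. Let $\Gamma_F$ act on $T$ through $y$. The lifts of $y$ are the $tx_y$ with $t\in Z^1(\Gamma_F,T)$. For $v\notin S\cup\fm$, the element $g_v(tx_y)$ is the product of $g_v(x_y)$ and the residue of $t$. The local weight at such a place is $1$, $q_v^{-s}$ or $0$ according as $g_v(tx_y)$ is trivial, lies in $C$, or neither. Its Fourier transform vanishes at ramified $\eta$, and at unramified $\eta$ it equals
\[\overline{\eta_v(g_v(x_y))}\,\Big(1+q_v^{-s}\sum_{g\in C^{\Frob_v}}\eta_v(g)\Big).\]

Consider $\Pi^*=T^*\rtimes(\Pi/T)$. The group $T$ has a filtration on whose graded pieces $J$ acts trivially, hence so does $T^*$. Thus $T^*\rtimes(J/T)$ is nilpotent of order $\#J$, and $\Pi^*$ is an extension. It acts on $\CC^C$: the group $\Pi/T$ permutes the basis, and $\theta\in T^*$ multiplies the basis vector $g$ by $\exp(2\pi i(\theta\circ g)/n)$.

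A cocycle representing $\eta$ defines, together with $y$, an element of $X(\Pi^*)$, and hence a representation $\rho_{y,\eta}$ of $\Gamma_F$ on $\CC^C$, as in \cite[\S3.3]{DY}. Its trace at $\Frob_v$ is the sum over $g$ above. Since $\Gamma_F$ is transitive on $C$, the representation is induced from a character $\chi_\eta$ of the stabilizer of a fixed element of $C$. So $\rho_{y,\eta}\in\mathcal R$. The map $\eta\mapsto\chi_\eta$ is a homomorphism.

Now \eqref{eq:poisson} gives, for $\Re(s)>1$,
\begin{equation}\label{eq:one}
Z^C_\phi(s)=\text{constant}+\sum_y\sum_\eta\kappa_{y,\eta}(\phi)\,L^\flat_\fm(s,\rho_{y,\eta}),
\end{equation}
where $\eta$ is unramified outside $S\cup\fm$ and
\[\kappa_{y,\eta}(\phi)=\frac{\#T}{\#H^0(F,T^*)}\prod_{v\notin S\cup\fm}\overline{\eta_v(g_v(x_y))}\int_{\prod_{v\in S\cup\fm}H^1(F_v,T)}\phi(tx_y)\langle\eta,t\rangle\,dt.\]
We have $\kappa_{y,\eta}(\phi)\ll|\fm|^\epsilon$. By Lemma~\ref{lem:count} for $\Pi^*$, there are $\ll|\fm|^\epsilon$ pairs $(y,\eta)$. So (G1) follows from Proposition~\ref{prop:lind}.

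Let $\mathcal B_y$ be the group of $\eta$ in \eqref{eq:one} with $\chi_\eta=1$. Only these give a pole at $s=1$, and they satisfy $\rho_{y,\eta}\cong\rho_{y,0}$. Hence
\begin{equation}\label{eq:res}
\Res_{s=1}Z^C_\phi=\sum_y\kappa_y(\phi)\Res_{s=1}L^\flat_\fm(s,\rho_{y,0}),\qquad\kappa_y(\phi):=\sum_{\eta\in\mathcal B_y}\kappa_{y,\eta}(\phi).
\end{equation}
Take the sum over $\eta$ inside the integral. It is the sum of a character of $\mathcal B_y$, so it equals $0$ or $\#\mathcal B_y$. Thus $\kappa_y(\phi)\ge0$ if $\phi\ge0$.

In the situation of (G2), let $y_0$ be the image of $x_0$ and choose $x_{y_0}=x_0$. The contribution of the point $t=0$ then gives
\begin{equation}\label{eq:kappa}
\kappa_{y_0}(\phi)\ge n^{-\#S-\#\fm}\phi(x_0).
\end{equation}
Now (G2) follows from fact (c) of Subsection~\ref{ss:facts}.
\end{proof}

\subsection{Several sectors}
For use in Section~\ref{s:Q} we allow signs. A \emph{sign system} is a family of functions $\beta_v:X_v(\Pi)\to\{\pm1\}$ with two properties: $\beta_v=1$ on unramified lifts for $v\notin S$, and $\prod_v\beta_v(x)=1$ for all $x\in X(\Pi)$.

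Let $C_1,\dots,C_k$ be sectors, not necessarily distinct, and $\beta_1,\dots,\beta_k$ sign systems. For a test function $\phi$ of level $\fm$ and $\Re(s_j)>1$, put
\[Z_\phi(\bs)=\sum_{x\in X^\circ(\Pi)}\phi(x)\prod_{v\in\fr(x)\setminus\fm}\ \sum_{j:\,g_v(x)\in C_j}\beta_{j,v}(x)q_v^{-s_j}.\]

\begin{prop}\label{prop:several}
Suppose that the $C_j$ are good. There are $\delta,A>0$ and a moderate function $M$, independent of $\phi$, such that $\prod_j\ell(s_j)\cdot Z_\phi(\bs)$ extends holomorphically to the region where all $\Re(s_j)>1-\delta$, and is bounded there by $M(\fm)\prod_j|s_j|^A$.
\end{prop}

\begin{proof}
Fix $j$ and expand the product over $v$. Let $\fn_i$ be the set of places at which the index $i$ is chosen. We obtain
\begin{equation}\label{eq:expand}
Z_\phi(\bs)=\sum_{\bn}\prod_{i\ne j}|\fn_i|^{-s_i}\,Z^{C_j}_{\phi_\bn}(s_j).
\end{equation}
Here $\bn=(\fn_i)_{i\ne j}$ runs over the tuples of sets disjoint from each other and from $\fm$. The test function $\phi_\bn$ has level $\fm'=\fm\cup\bigcup_{i\ne j}\fn_i$ and is given by
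\[\phi_\bn=\phi\cdot\prod_{i\ne j}\prod_{v\in\fn_i}\big(1_{g_v\in C_i}\,\beta_{i,v}\big)\cdot\prod_{v\in S\cup\fm'}\beta_{j,v}.\]
The last factor replaces $\prod_{v\in\fn_j}\beta_{j,v}$, by the product formula.

Choose $\delta_0\in(0,1/2)$, $A\ge1$ and $M_0$ for which (G1) holds for all the $C_j$. Put $\sigma=1+\delta_0/(2k)$ and
\[\Omega_j=\{\bs:\Re(s_j)>1-\delta_0,\ \Re(s_i)>\sigma\text{ for }i\ne j\}.\]
By \eqref{eq:expand}, the function $\Phi=Z_\phi\prod_i\ell(s_i)s_i^{-A}$ extends holomorphically to $\Omega_j$, where
\[\Phi\ll M(\fm):=\sum_{\fn\cap\fm=\emptyset}k^{\#\fn}M_0(\fm\cup\fn)|\fn|^{-\sigma}.\]
The function $M$ is moderate. Two of the $\Omega_j$ meet only inside the region of absolute convergence, so $\Phi$ is holomorphic on the connected tube $\bigcup_j\Omega_j$.

By Bochner's theorem \cite[Theorem 2.5.10]{Ho}, a holomorphic function on a connected open tube extends to its convex hull. The extension of $\Phi$ takes no new value $z$, because $1/(\Phi-z)$ extends as well. So the bound persists. Averaging the corners of the $\Omega_j$ shows that the hull contains the region where all $\Re(s_i)>1-\delta_0/(2k)$.
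\end{proof}

\subsection{The order of the pole}
In the rest of this section the $C_j$ are distinct and good, and all signs are trivial. Write $\one=(1,\dots,1)$.

\begin{prop}\label{prop:pos}
Suppose that $\phi$ takes values in $\{0,1\}$, and that $\phi(x_0)=1$ for some $x_0\in X^\circ(\Pi)$ with $\fr(x_0)\subset\fm$. Then $\prod_j(s_j-1)\cdot Z_\phi(\bs)$ is strictly positive at $\one$.
\end{prop}

\begin{proof}
The value is non-negative, and for $k=1$ it is positive by (G2). We use induction on $k$. Put $r=k-1$, and allow constants to depend on $\phi$.

Let $f=\sum_\bn f_\bn\prod_{i\le r}|\fn_i|^{-s_i}$ be the series attached to $\phi$ and $C_1,\dots,C_r$. By \eqref{eq:expand} and (G1), for $\Re(s_i)>1$ we have
\[h:=\Res_{s_k=1}Z_\phi=\sum_\bn h_\bn\prod_{i\le r}|\fn_i|^{-s_i},\qquad h_\bn=\Res_{s=1}Z^{C_k}_{\phi_\bn}\ge0.\]
Write $|\bn|=\prod_i|\fn_i|$. Lemma~\ref{lem:count} gives $f_\bn\ll|\bn|^\epsilon$. If $f_\bn\ne0$, then (G2) applies to $\phi_\bn$ and gives $h_\bn\gg|\bn|^{-\epsilon}$. Therefore
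\begin{equation}\label{eq:compare}
h_\bn\gg f_\bn|\bn|^{-\epsilon}.
\end{equation}

By Proposition~\ref{prop:several}, the functions $f^*=f\prod_{i\le r}(s_i-1)$ and $h^*=h\prod_{i\le r}(s_i-1)$ are holomorphic on a polydisc about $\one$, say of radius $4u_0$. For $0<u\le u_0$, the coefficient of $(z_1\cdots z_r)^m$ in $f(1+u-z_1,\dots,1+u-z_r)$ is
\[\partial_m(f,u)=\sum_\bn f_\bn|\bn|^{-1-u}\prod_i\frac{(\log|\fn_i|)^m}{m!}.\]
Write $f^*=f^*(\one)+\sum_i(s_i-1)f_i$ with each $f_i$ holomorphic on the polydisc. The $i$-th term contributes to $f$ a function with no pole along $s_i=1$. Apply Cauchy's estimate to it, with $|z_i|=2u$ and $|z_j|=u(1-1/m)$ for $j\ne i$. As $m\to\infty$ we get
\[\partial_m(f,u)=u^{-r(m+1)}\big(f^*(\one)+O_u(m^r2^{-m})\big).\]
The same formula holds for $h$.

By induction $f^*(\one)>0$. Take $u=u_0/2$ and $\epsilon<u$. Then \eqref{eq:compare} gives
\[\partial_m(h,u)\gg\partial_m(f,u+\epsilon)\gg(u+\epsilon)^{-rm}\]
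for large $m$. If $h^*(\one)$ were zero, we would obtain $m^r2^{-m}\gg(1+\epsilon/u)^{-rm}$. This is false once $(1+\epsilon/u)^r<2$.
\end{proof}

\subsection{Counting}
For $\phi\ge0$, let $N_\phi(Y)$ be the sum of $\phi(x)$ over the $x$ occurring in $Z_\phi$ with $|\fr(x)\setminus\fm|\le Y$.

\begin{lem}\label{lem:taub}
There are $\delta>0$ and a moderate function $M$ such that, for all test functions $\phi\ge0$ of level $\fm$ and all $Y>0$,
\[N_\phi(Y)=Y\sum_{i<k}p_{\phi,i}(\log Y)\cdot(\log Y)^i+O\big(M(\fm)Y^{1-\delta}\big).\]
The functions $p_{\phi,i}$ are $\ll M(\fm)$. They are constant for number fields and have period $d\log q$ for function fields. The statement remains true when $\delta$ is decreased. If $k\ge1$ and $\phi$ is as in Proposition~\ref{prop:pos}, then $\inf p_{\phi,k-1}>0$.
\end{lem}

\begin{proof}
For $k=0$ this is Lemma~\ref{lem:count}. Let $k\geq1$ and $Z(s)=Z_\phi(s,\dots,s)$. By Proposition~\ref{prop:several}, $\ell(s)^kZ(s)$ is holomorphic and bounded by $M(\fm)|s|^A$ on some half-plane $\Re(s)\ge1-\delta_0>0$, with $A$ an integer. Assume first that $Y\ge1$.

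For a number field, take a smooth cutoff decreasing from $1$ on $[0,1]$ to $0$ on $[1+\tau,\infty)$, where $0<\tau\le1$. We choose it so that its Mellin transform is $1/s+O(\tau)$ near $s=1$ and is $\ll\tau^{-A-1}|s|^{-A-2}$ for $1-\delta_0\le\Re(s)\le2$. The smoothed count then equals
\[\Res_{s=1}\frac{Z(s)Y^s}{s}+O\big(M(\fm)(\tau Y(\log2Y)^k+\tau^{-A-1}Y^{1-\delta_0})\big).\]
The number $N_\phi(Y)$ lies between the smoothed counts at $Y/(1+\tau)$ and at $Y$. Taking $\tau=Y^{-\delta_0/(A+2)}$ gives the formula.

For a function field, $Z$ is a power series in $z=q^{-s}$, and $N_\phi(Y)$ is the coefficient of $z^{\lfloor\log_qY\rfloor}$ in $Z/(1-z)$. Move the contour to $|z|=q^{\delta_0-1}$. The poles crossed have order at most $k$ and satisfy $(qz)^d=1$, which gives the formula.

In both cases Cauchy's estimate gives $p_{\phi,i}\ll M(\fm)$. For $Y<1$ we have $N_\phi(Y)=0$, and the error term absorbs the main term for any $\delta>0$.

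Finally, under the last hypothesis $Z$ has a pole of order $k$ at $1$, so $p_{\phi,k-1}$ is not identically zero. Since $N_\phi$ is non-negative and non-decreasing, so is $u\mapsto e^up_{\phi,k-1}(u)$. By periodicity the infimum of $p_{\phi,k-1}$ is positive.
\end{proof}

\begin{prop}\label{prop:stratum}
Let $\Pi\subset\Pi_0$ map onto $\Gal(E/F)$, and suppose that its minimal sectors are good. The number of $x\in X^\circ(\Pi)$ which lie in $U$ and have $H(x)\le B$ admits an expansion \eqref{eq:main}, with $b(\Pi)$ in place of $b$. If $b(\Pi)\ge1$, the top coefficient is non-negative. It is bounded below by a positive constant if moreover some $x_0\in X^\circ(\Pi)$ lies in $U$.
\end{prop}

\begin{proof}
Replacing $H$ by $H^a$, we assume $a=1$. Choose $\theta>1$ such that all non-minimal sectors have weight at least $\theta$. Let $C_1,\dots,C_k$ be the minimal sectors of $\Pi$, and put $\fu=\Sigma\setminus S$.

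Given $x$, let $\fn$ be the set of places outside $S\cup\fu$ at which it has a non-minimal type. Put $\fm=\fu\cup\fn$ and $\xi=(x_v)_{v\in S\cup\fm}$. Then
\[H(x)=H(\xi)\,|\fr(x)\setminus\fm|,\qquad\text{where }H(\xi):=\prod_{v\in S\cup\fm}H_v(\xi_v)\gg|\fn|^\theta.\]
Our count is therefore $\sum_{\fn,\xi}N_{1_\xi}(B/H(\xi))$. The sum is over the $\xi$ which satisfy the condition $U$ and have non-minimal type at each place of $\fn$. For each $\fn$ there are $\ll|\fm|^\epsilon$ of them.

Apply Lemma~\ref{lem:taub} with $\delta$ so small that $\sigma:=\min(2,\theta(1-\delta))>1$. For a suitable moderate function $M$, the error terms add up to
\[\ll B^{1-\delta}\sum_\fn M(\fu\cup\fn)|\fn|^{-\sigma}\ll|\fu|^\sigma B^{1-\delta}.\]
Expand the powers of $\log B-\log H(\xi)$ in the main terms. The same bound shows that the resulting coefficients are absolutely summable. This gives \eqref{eq:main}, and the top coefficient is a sum of non-negative terms.

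Given $x_0$, take $\fm=\fu\cup\fr(x_0)$ and let $\xi$ be the image of $x_0$ at $S\cup\fm$. The count is at least $N_{1_\xi}(B/H(\xi))$, which is $\gg_\xi B(\log B)^{k-1}$ for large $B$ by Lemma~\ref{lem:taub}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
A torsor $x$ corresponds to $n/\#\Aut(x)$ elements of $X(\Pi_0)$. By Lemma~\ref{lem:strata}, $N(U,B)$ is thus a linear combination, with positive coefficients, of the counts of Proposition~\ref{prop:stratum} for certain groups $\Pi$ with $b(\Pi)\le b$. So is the count weighted by $1/\#\Aut(x)$. The minimal sectors of each $\Pi$ are commutative, hence good by Proposition~\ref{prop:one}. This proves \eqref{eq:main}. The group $\Pi_0$ occurs in the combination, $b(\Pi_0)=b$, and $X^\circ(\Pi_0)\ne\emptyset$. The statements on $p_{b-1}$ follow.
\end{proof}

\section{Proof for sectors commutative modulo the centre}\label{s:Q}

\subsection{Splitting a sector}
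In this subsection $F=\QQ$. Let $\Pi$ be an extension, and $D\subset J$ a subgroup which is central in $\Pi$ and killed by $2$. We identify $D(-1)$ with $D$.

A test function is \emph{$D$-invariant} if it is unchanged when a component $x_p$ is multiplied by an unramified homomorphism $\Gamma_p\to D$, and when $x_\infty$ is multiplied by any homomorphism $\Gamma_\infty\to D$.

\begin{prop}\label{prop:Q}
Let $C$ be a sector which generates a commutative subgroup of $J/D$. Then \textup{(G1)} and \textup{(G2)} hold for $D$-invariant test functions.
\end{prop}

\begin{proof}
Let $T\subset J$ be the subgroup generated by $C$. If $g$ and $zg$ both lie in $C$, with $z\in D$, then $zC=C$. Hence the commutators of generators of $T$ lie in $\{z\in D:zC=C\}$. We replace $D$ by this subgroup. If it is trivial, Proposition~\ref{prop:one} applies.

Otherwise $D\subset T$, and $C$ is the full preimage of a commutative sector $\bar C$ of $\bar\Pi=\Pi/D$. We denote reduction modulo $D$ by a bar.

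\smallskip
(1) \emph{Passing to $\bar\Pi$.} The obstruction to lifting $\bar x\in X(\bar\Pi)$ to $\Pi$ lies in $H^2(\QQ,D)$. Let $o_v(\bar x)\in H^2(\QQ_v,D)=D$ be its local components. By the Brauer--Hasse--Noether theorem, their product is $1$, and $\bar x$ lifts if and only if all of them are trivial. In particular $\beta_\lambda=(\lambda\circ o_v)_v$ is a sign system for each character $\lambda\in\widehat D$.

By the Kronecker--Weber theorem, $\Hom(\Gamma_\QQ,D)=\bigoplus_p\Hom(\ZZ_p^\times,D)$. So if $\bar x$ lifts, its lifts correspond bijectively to the families of local lifts at the finite places, almost all unramified, taken up to unramified twists. Let $p\notin S$. If $\bar x$ is unramified at $p$, there is one unramified class of local lifts and none of type $C$. If $\bar x$ has type $\bar C$, all local lifts have type $C$, and the number of classes is
\[\#D\cdot1_{o_p(\bar x)=1}=\sum_{\lambda\in\widehat D}\lambda(o_p(\bar x)).\]

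Let $\bar\phi(\bar x)$ be the sum of $\phi$ over the local lifts of $\bar x$ at $S\cup\fm$, taken up to the twists in the definition of $D$-invariance. Then $\bar\phi\ll|\fm|^\epsilon$, and $\bar\phi$ vanishes unless $o_v=1$ for all $v\in S\cup\fm$. Let $\bar Z((s_\lambda)_\lambda)$ be the series attached to $\bar\Pi$ and $\bar\phi$, with one copy of $\bar C$, signed by $\beta_\lambda$, for each $\lambda\in\widehat D$.

If $\bar x$ is surjective and $x$ has type $C$ somewhere, then $x(\Gamma_\QQ)$ is transitive on $C$ and contains $T$, so $x$ is surjective. Therefore
\begin{equation}\label{eq:diag}
Z^C_\phi(s)=\bar Z(s,\dots,s)+\text{constant},
\end{equation}
with a constant $\ll|\fm|^\epsilon$. Proposition~\ref{prop:several} now gives (G1) with $(s-1)^{\#D}$ in place of $\ell(s)$. It remains to show that the pole at $s=1$ is at most simple and to compute its residue. Then (G1) follows by the maximum principle.

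\smallskip
(2) \emph{One residue.} Let $s_1$ be the variable of the trivial character. We compute $\Res_{s_1=1}\bar Z$ from \eqref{eq:expand} and \eqref{eq:res}, using the same base lifts $\bar x_y$ for all $\bn=(\fn_\lambda)_{\lambda\ne1}$.

Only those $y\in X^\circ(\Pi/T)$ with $\fr(y)\subset\fm$ contribute, as $\bar\phi_\bn$ imposes the type $\bar C$ on each $\fn_\lambda$. Suppose that $\chi_\eta=1$. Then $\rho_{y,\eta}\cong\rho_{y,0}$ is unramified outside $S\cup\fm$. Since $\bar T^*$ acts faithfully on $\CC^{\bar C}$, so is $\eta$. Thus $\mathcal B_y$ does not depend on $\bn$. Comparing traces also shows that $\eta_p(\bar g)=1$ for $p\notin S\cup\fm$ and $\bar g\in\bar C^{\Frob_p}$. It follows that
\[\kappa_y(\bar\phi_\bn)=\kappa_y(\bar\phi)\prod_{\lambda\ne1}\prod_{p\in\fn_\lambda}\tau_\lambda(p),\qquad\tau_\lambda(p):=\sum_{\bar g\in\bar C^{\Frob_p}}\mathbb E_{\bar g}\,\lambda(o_p).\]
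Here $\mathbb E_{\bar g}$ is the mean over the local lifts $\bar x$ of $y$ with $g_p(\bar x)=\bar g$. For these, $\bar x(\Frob_p)$ runs through the coset of $\bar T$ above $y(\Frob_p)$.

We identify $\tau_\lambda$ with a trace. Lift $\bar g$ to $g\in C$ and $\bar x(\Frob_p)$ to $f\in\Pi$. Then ${}^fg=zg$ for an element $z\in D$ which does not depend on these choices. By the description of local lifts in Subsection~\ref{ss:ext}, $\bar x$ lifts to $\Pi/\ker\lambda$ if and only if $\lambda(z)=1$. As $\lambda$ takes the values $\pm1$, we get $\lambda(o_p)=\lambda(z)$.

Decompose $\CC^C=\bigoplus_\lambda V_\lambda$ under multiplication by $D$. The trace of $f$ on $V_\lambda$ is the sum of $\lambda(z)$ over the $\bar g$ fixed by $f$. Averaging over a coset of $T$ gives
\[\tau_\lambda(p)=\tr\big(y(\Frob_p)\mid V_\lambda^T\big).\]
Summing over $\bn$, we obtain for $\Re(s_\lambda)>1$
\[\Res_{s_1=1}\bar Z=\sum_y\kappa_y(\bar\phi)\Res_{s=1}L^\flat_\fm(s,\rho_{y,0})\prod_{p\notin S\cup\fm}\Big(1+\frac{\sum_{\lambda\ne1}\tau_\lambda(p)p^{-s_\lambda}}{1+\tau_1(p)/p}\Big).\]

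The $\Pi$-invariants of $\CC^C$ form a line, which lies in $V_1$. As $y$ is surjective, $V_\lambda^T$ has no $\Gamma_\QQ$-invariants for $\lambda\ne1$, so $L(s,V_\lambda^T)$ is holomorphic at $1$. The Euler product above is $\prod_{\lambda\ne1}L(s_\lambda,V_\lambda^T)$ times a product converging absolutely for $\Re(s_\lambda)>3/4$. Hence $\Res_{s_1=1}\bar Z$ is holomorphic at $\one$. Since $V_1^T=\rho_{y,0}$ and $\bigoplus_\lambda V_\lambda^T=\CC^{C/T}$, its value there is
\[\varrho=\sum_y\kappa_y(\bar\phi)\Res_{s=1}L^\flat_\fm(s,\CC^{C/T}),\]
where $\Gamma_\QQ$ acts on $C/T$ through $y$, transitively.

\smallskip
(3) \emph{The diagonal.} For $\mu\in\widehat D$, the product of $\mu(o_p(\bar x))$ over $p\notin S\cup\fm$ equals $1$ on the support of $\bar\phi$. So $\bar Z$ is invariant under the substitution $s_\lambda\mapsto s_{\lambda\mu}$, and step (2) applies to every variable.

Let $\Phi=\bar Z\prod_\lambda(s_\lambda-1)$, which is holomorphic near $\one$. Its restriction to $s_\mu=1$ is $\prod_{\lambda\ne\mu}(s_\lambda-1)$ times a holomorphic function with value $\varrho$ at $\one$. Every monomial of degree less than $\#D$ omits some variable. Hence
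\[\Phi=\varrho\sum_\mu\prod_{\lambda\ne\mu}(s_\lambda-1)+(\text{terms of degree at least }\#D\text{ in the }s_\lambda-1).\]
By \eqref{eq:diag}, the pole of $Z^C_\phi$ at $1$ is at most simple, with residue $\#D\cdot\varrho$.

In the situation of (G2), we have $\bar\phi\ge0$ and $\bar\phi(\bar x_0)\ge1$. All terms of $\varrho$ are then non-negative, and \eqref{eq:kappa} together with fact (c) gives $\varrho\gg|\fm|^{-\epsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
For $\Pi\subset\Pi_0$, take $D=D_0\cap\Pi$. Proposition~\ref{prop:Q} applies to every minimal sector of $\Pi$.

With trivial signs, the proofs of Propositions~\ref{prop:several} and~\ref{prop:pos} only multiply a test function by indicator functions of types. This preserves $D$-invariance. So these propositions and Lemma~\ref{lem:taub} hold for $D$-invariant test functions.

In the proof of Proposition~\ref{prop:stratum}, replace each $\xi$ by its orbit under the twists in the definition of $D$-invariance. This is possible because an inertial height is constant on such orbits. We conclude as for Theorem~\ref{thmA}.
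\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{corMalle}]
The norm of the discriminant is a height whose weight is the index, and its invariants $a,b$ are Malle's \cite[\S\S2.3 and 2.5]{DY}. An element of minimal index has prime order. Indeed, if a prime $p$ properly divides the order of $g$, then $g^p\ne1$ has more cycles than $g$.

In case (1), the minimal sectors are commutative. In case (2), those of odd order are commutative. If $g$ is an involution and $g'$ is a conjugate of $g$, then $[g,g']$ lies in the third term of the lower central series, so it is central. Hence $[g,g']^2=[g^2,g']=1$, and the hypothesis of Theorem~\ref{thmB} holds. In both cases the conclusion of Proposition~\ref{prop:stratum}, without local conditions, holds for every $\Pi$.

Each field to be counted comes from the same number of surjections $\Gamma_F\to G$. These surjections form the union of the $X^\circ(\Pi)$, for the subgroups $\Pi\subset G\times\Gal(E/F)$ which map onto both factors. The group $\Pi_0$ acts on the elements of order $p$ of $G(-1)$ through $G_p\times\Gal(F(\mu_p)/F)$, where $G_p$ is the Sylow $p$-subgroup. These two factors have coprime orders, so $\Pi$ maps onto their product. Thus every minimal sector of $\Pi$ is a sector of $G$, and $b(\Pi)\le b$. The group $\Pi_0$ contributes a positive multiple of $B^a(\log B)^{b-1}$.
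\end{proof}

\begin{proof}[Proof of Corollary~\ref{corCl}]
Let $V=(\ZZ/8\ZZ)^k$ and $G=V\rtimes\{\pm1\}$. Consider the homomorphisms $x:\Gamma_\QQ\to G$ which send complex conjugation outside $V$ and satisfy $x(I_p)\cap V=1$ for all $p$. Such an $x$ determines an imaginary quadratic field $K$ and a homomorphism $\Cl(K)\to V$. The Hilbert class field of $K$ has Galois group $\Cl(K)\rtimes\{\pm1\}$ over $\QQ$. Hence each $K$ arises from exactly $\#V\cdot(\#\Cl(K)[8])^k$ homomorphisms $x$.

Outside $S$, the condition says that the type of $x$ at each ramified place consists of elements of $G\setminus V$. Two conjugate elements of $G\setminus V$ have commutator in $4V=D_0$. The conditions at $S$ and the $S$-part of $|\Delta_K|$ are $D_0$-invariant. We may therefore apply Lemma~\ref{lem:taub} as in the proof of Theorem~\ref{thmB}, with $\fm=\emptyset$, to each $\Pi\subset\Pi_0$ and each value of this $S$-part. This gives the asymptotic formula.

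The set $J\setminus V$ has at most $[J\cap V:2(J\cap V)]\le2^k$ conjugacy classes, so $\deg P\le2^k-1$. Equality holds because, by genus theory, the sum of $(\#\Cl(K)[2])^k$ is already $\gg B(\log B)^{2^k-1}$.
\end{proof}

\end{document}
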